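\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\qed}{\hfill\rule{0.2cm}{0.2cm}\vspace{3mm}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{\Large\bf PSPACE has quantum interactive proof systems\\ with one-qubit answers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-message quantum proof systems in which the verifier sends halves of
EPR pairs and the prover gives a very short answer.
One-bit answers are known to give only BQP.
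We prove that an answer chosen from three symbols gives all of PSPACE, with an
inverse-polynomial gap, and that a one-qubit answer does so with perfect
completeness.
It follows that optimal discrimination of three states given by circuits is
PSPACE-complete.
The same construction shows that it is PSPACE-complete to decide whether a
circuit's output is close to separable or far from separable in one-way LOCC
distance.
\end{abstract}

\section{Introduction}

Quantum messages can replace a great deal of interaction.
The classical proof systems for PSPACE \cite{LFKN,Shamir,Shen} use polynomially
many rounds, but Watrous \cite{Watrous} showed that a quantum verifier needs
only a constant number.
Three messages suffice for every quantum proof system \cite{KW}, the resulting
class QIP equals PSPACE \cite{JJUW}, and Liu \cite{Liu} recently proved that two
messages suffice, the first consisting of halves of EPR pairs.
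In each of these protocols the prover sends polynomially many qubits.
This paper asks how little the prover can send.

Provers that send logarithmically many bits are called \emph{laconic}
\cite{GVW}.
Beigi, Shor, and Watrous \cite{BSW} proved that a laconic quantum prover
answering classical public coins gives only BQP, and observed that one bit
answering a quantum question already gives the class QSZK of problems with
quantum statistical zero-knowledge proofs.
Hu and Liu \cite{HL} then defined the class $\mathrm{QIP}_{\ell\text{-bit}}(2)$
of problems having two-message systems with $\ell$-bit answers and
inverse-polynomial gap, and its subclass qc-QAM$[\ell]$, in which the question
consists of halves of EPR pairs.
They proved that qc-QAM$[1]=\mathrm{BQP}$, and that answers of
$O(\sqrt{\log n})$ bits to such a question give only BQP when the gap is
constant.
For $2\le\ell\le O(\log n)$ the power of both classes remained open.
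The best known lower bounds were QSZK for the first and BQP for the second.

We settle this problem.
Call a two-message system whose question consists of halves of EPR pairs an
\emph{EPR proof system}.

\begin{theorem}\label{thm:main}
Every language in PSPACE has
\begin{enumerate}
\item[(a)] an EPR proof system with inverse-polynomial gap in which the answer
is one of three symbols, and
\item[(b)] an EPR proof system with completeness $1$ and soundness error
$1-1/\poly(n)$ in which the answer is one qubit.
\end{enumerate}
\end{theorem}

By teleportation the qubit may be replaced by two bits.
Since $\mathrm{QIP}=\mathrm{PSPACE}$, it follows that
qc-QAM$[\ell]=\mathrm{QIP}_{\ell\text{-bit}}(2)=\mathrm{PSPACE}$ for all
$2\le\ell\le O(\log n)$.
The results of Hu and Liu show that the theorem is optimal in two respects,
unless $\mathrm{BQP}=\mathrm{PSPACE}$: three symbols cannot be reduced to two,
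and the gap cannot be made constant.

Our method also determines the complexity of detecting entanglement.
Hayden, Milner, and Wilde \cite{HMW} considered the problem of deciding whether
the bipartite mixed state output by a given circuit is close to separable in
trace norm or far from separable in one-way LOCC distance.
They placed it in QIP(2) and proved it QSZK-hard, and NP-hard under Cook
reductions.
Its exact complexity was left open (see also \cite{GHMW}).

\begin{theorem}\label{thm:sep}
Fix $\epsilon\in(0,1)$.
Given a circuit that outputs a bipartite state, it is PSPACE-hard under Karp
reductions to decide whether the state is within $\epsilon$ of a separable state
in trace norm, or at one-way LOCC distance at least $2-\epsilon$ from every
separable state.
\end{theorem}

For small $\epsilon$ the upper bound of \cite{HMW} applies, so the problem is
PSPACE-complete.

Here is an informal account of the technique.
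Suppose a verifier tries to spot-check a single round of the classical protocol,
by showing the prover its random numbers and asking for the polynomial of that
round.
The answer is short, but the attempt fails, as the prover can tailor the
polynomial to the point at which it will be evaluated.
Watrous's idea \cite{Watrous} is to keep the random numbers in superposition.
An answer that depends on a later random number disturbs that number, and a
Walsh--Hadamard measurement reveals the disturbance.
We apply this test to one round.
The honest prover measures its halves of the EPR pairs so as to leave the
verifier with a superposition over all values of that round's random number, and
announces the round, the polynomial, and a pattern of signs.
The other random numbers need not be sent, because they sit in the verifier's
own register.
The answer thus has logarithmic length.

The linear program behind this first step is essentially that of Liu
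\cite{Liu}, who also arranges the claims of the classical protocol in a cycle
and asks for them to be covered uniformly.
His prover returns polynomially many qubits, including a full evaluation point.
The main new work here is in shortening the answer.
To reach three symbols we lay out the possible answers along a path.
The prover conveys answer $a$ by leaving a clock register of the verifier
supported on positions $a-1$ and $a$, and sends only $a \bmod 3$.
To reach one qubit with perfect completeness we restate the problem as that of
fitting one operator between given upper and lower bounds, and this restatement
also yields Theorem~\ref{thm:sep}.

Section~\ref{sec:def} gives definitions, and Section~\ref{sec:log} gives the
protocol with logarithmic answers.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:short} and
Theorem~\ref{thm:sep} in Section~\ref{sec:sep}.
Section~\ref{sec:end} lists some open problems.

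\section{Definition of EPR proof systems}\label{sec:def}

EPR proof systems were introduced, with long answers, by Kobayashi, Le Gall, and
Nishimura \cite{KLN}.
The verifier prepares polynomially many EPR pairs, sends one half of each to the
prover, and receives an answer.
It then runs a polynomial-time generated circuit on the answer and its own
halves, and accepts or rejects.
We use a finite universal gate set containing the NOT, Toffoli, and
Walsh--Hadamard gates.
The system has completeness $c$ and soundness error $s$ if some prover is
accepted with probability at least $c$ on each input in the language, and no
prover is accepted with probability more than $s$ on any other input.
The gap is $c-s$.

Let the verifier's halves have dimension $d$.
If the answer is classical, the prover's strategies correspond exactly to
measurements, meaning families $M_a\succeq0$ with $\sum_aM_a=I$.
On answer $a$ the verifier holds the unnormalized state $M_a/d$.
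(The prover measures with the transposes of the $M_a$.)
If the answer is a qubit, strategies correspond exactly to Choi operators:
the verifier holds $X/d$, where $X$ is any positive semidefinite operator on
$\mathbb{C}^2\otimes\mathbb{C}^d$ with $\bra0X\ket0+\bra1X\ket1=I$.

We allow $d$ not to be a power of two.
The verifier then embeds its space in a register of qubits, and accepts if it
finds the register outside that space.
This multiplies all rejection probabilities by the same known factor, which is
at least $1/\poly(n)$ in our protocols.

For Hermitian $X$, let $\nu(X)$ be the maximum of $-\tr(PX)$ over
$0\preceq P\preceq I$.
Thus $\nu(X)\le\|X-E\|_1$ for every $E\succeq0$.
For $X\succeq0$ and any operators $F,G$, the identity
$GXG^*-FXF^*=(G-F)XG^*+FX(G-F)^*$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cs}
\|GXG^*-FXF^*\|_1\le
\sqrt{\tr\,(G-F)X(G-F)^*}\,\Bigl(\sqrt{\tr GXG^*}+\sqrt{\tr FXF^*}\Bigr).
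\end{equation}

\section{Logarithmic answers for the QBF problem}\label{sec:log}

It suffices to treat the PSPACE-complete problem of deciding whether a
quantified Boolean formula $Q=Q_1x_1\cdots Q_nx_n\,B(x_1,\ldots,x_n)$ is true.
We may take $B$ to be in conjunctive normal form with at most three occurrences
of each variable.
To arrange this, replace the occurrences of each variable by fresh copies,
quantified existentially and innermost, and tie them to the original by a cycle
of implications.
All thresholds below depend only on $n$, which can be padded to a fixed
polynomial in the input length.

\subsection{A classical protocol for QBF}

We recall the polynomials of Shen's protocol \cite{Shen}.
Let $N=n(n+1)$, and let $\F$ be the field with $q$ elements, where $q$ is the
power of two satisfying $8N\le q<16N$.
Let $p_N$ be the product over the clauses of $B$ of $1-\prod(1-\lambda)$, where
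$\lambda$ ranges over the literals of the clause, written as $x_i$ or $1-x_i$.
Define $p_{N-1},\ldots,p_0$ by steps of the form
\[
p_{j-1}(x)=\phi_j\bigl(x_{i(j)},\;p_j(x)|_{x_{i(j)}=0},\;p_j(x)|_{x_{i(j)}=1}\bigr).
\]
For $i=n,\ldots,1$ in turn, we first linearize each of the $n$ variables, using
$\phi(z,u,v)=(1-z)u+zv$.
We then eliminate $x_i$, using $\phi(z,u,v)=uv$ if $Q_i=\forall$ and
$\phi(z,u,v)=u+v-uv$ if $Q_i=\exists$.
Every $p_j$ has degree at most three in each variable, $p_N$ is easy to
evaluate, and $p_0$ is the constant $1$ if $Q$ is true and $0$ otherwise.

A \emph{$j$-line} is a set $\ell$ of $q$ points of $\F^n$ that differ only in
coordinate $i(j)$.
The \emph{correct} polynomial for $(j,\ell)$ is the restriction of $p_j$ to
$\ell$.
For a univariate polynomial $g$ of degree at most three, put
\[
\old_j(g,x)=\phi_j(x_{i(j)},g(0),g(1)),\qquad
\new_j(g,x)=\begin{cases}g(x_{i(j)})&\text{if }j<N,\\ 1&\text{if }j=N.\end{cases}
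\]
In round $j$ of the classical protocol the prover sends $g$, to reduce the claim
that $p_{j-1}$ has the old value to the claim that $p_j$ has the new value at a
random point of the line.
(The constant $1$ in round $N$ joins the end of the protocol to its beginning.)
We need two properties.
\begin{enumerate}
\item If $g$ is correct for $(j,\ell)$ and $x\in\ell$, then
$\old_j(g,x)=p_{j-1}(x)$, and $\new_j(g,x)=p_j(x)$ when $j<N$.
\item If $g$ is incorrect for $(j,\ell)$ and $j<N$, then $\new_j(g,x)=p_j(x)$
for at most three points $x\in\ell$.
\end{enumerate}
A triple $(j,\ell,g)$ is \emph{allowed} if $1<j<N$, or $j=1$ and the old value
is $1$, or $j=N$ and $g$ is correct.
This can be decided in polynomial time.

\subsection{Quantum verifier's protocol}

Let $\Omega=\mathbb{Z}_N\times\F^n\times\F$, and call its elements
\emph{claims}.
Write $D=|\Omega|$ and $\HH=\mathbb{C}^\Omega$.
To each allowed triple we associate the \emph{block}
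\[
e(j,\ell,g)=\{(j,x,\new_j(g,x)):x\in\ell\}\;\cup\;
\{(j-1,x,v):x\in\ell,\ v\ne\old_j(g,x)\}.
\]
A claim of the first kind has \emph{position} $(x_{i(j)},0)$ in the block, and
one of the second kind has position $(x_{i(j)},v-\old_j(g,x))$.
This matches the block bijectively with $\F^2$, whose elements we regard as bit
strings.
For $s\in\F^2$ put
\[
\ket{e,s}=\frac1q\sum_{\omega\in e}(-1)^{s\cdot\mathrm{position}(\omega)}\ket\omega .
\]
For fixed $e$ these vectors form an orthonormal basis for the span of the claims
in $e$.
Blocks with the same $j$ and $g$ but different lines are disjoint.
Hence for each $a=(j,g,s)$ we have projections
\[
\Pi_a=\sum_{\ell:\ (j,\ell,g)\text{ allowed}}\proj{e(j,\ell,g),s},
\qquad R_a=I-\Pi_a .
\]
There are $Nq^6$ such answers $a$.
We add dummy answers with $\Pi_a=0$ to bring the number to $k=q^7$, and number
the answers $1,\ldots,k$.

The protocol appears in Figure~\ref{fig:log}.
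Steps 2 and 3 use only reversible classical computation and Walsh--Hadamard
gates, and reject a state $\rho$ with probability exactly $\tr(R_a\rho)$.

\begin{figure}[ht]
\hrule\vspace{2mm}
\begin{enumerate}
\item Send half of a maximally entangled state on $\HH\otimes\HH$, and receive
$a=(j,g,s)$. Reject a dummy answer.
\item Reject unless the retained claim lies in a block $e(j,\ell,g)$ for some
$\ell$. Reversibly rewrite the claim as the pair consisting of $\ell$ and its
position.
\item Apply the Walsh--Hadamard transform to the position. Accept if it now
reads $s$, and reject otherwise.
\end{enumerate}
\hrule
\caption{The verifier's protocol with logarithmic answers.}\label{fig:log}
\end{figure}

\subsection{Proof of correctness}

For later use we prove soundness even against families of operators that are
only close to being measurements.
Put $\delta=q^{-4}$.

\begin{lemma}\label{lem:key}
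If $Q$ is true, there are mutually orthogonal projections $M_a\preceq\Pi_a$ with
$\sum_aM_a=I$.
If $Q$ is false, then all positive semidefinite $E_1,\ldots,E_k$ satisfy
\[
\sum_a\tr(R_aE_a)+\Bigl\|\sum_aE_a-I\Bigr\|_1\ \ge\ \delta D .
\]
\end{lemma}
{\bf Proof.}
Let $t_j=p_j$ for $0<j<N$, and let $t_0=t_N=1$.

Suppose $Q$ is true.
Then all triples with correct polynomials are allowed, and their blocks
partition $\Omega$.
Indeed, by property 1, the claim $(j,x,v)$ lies in just one of them: a block of
round $j$ if $v=t_j(x)$, and a block of round $j+1$ otherwise, with rounds taken
modulo $N$.
Let $M_{(j,g,s)}$ be the sum of $\proj{e(j,\ell,g),s}$ over the lines $\ell$ for
which $g$ is correct, and let $M_a=0$ for dummy answers.

Now suppose $Q$ is false.
Writing $[\cdot]$ for the indicator of a condition, give each claim the weight
\[
f(j,x,v)=q\,[v=t_j(x)]-1+[j=0\text{ and }v\ne1]-\frac3q .
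\]
Then $|f|\le q$, and the average of $f$ over $\Omega$ is
$(q-1)/(Nq)-3/q\ge1/(2N)$.

We claim that no block has positive weight.
Given a block $e(j,\ell,g)$, let $m_{\new}$ count the $x\in\ell$ with
$\new_j(g,x)=t_j(x)$, and let $m_{\old}$ count those with
$\old_j(g,x)=t_{j-1}(x)$.
The weight of the block is
\[
q\,(m_{\new}-m_{\old})+[j=1]\,q(q-1)-3q .
\]
If $j>1$ and $g$ is correct, then $m_{\old}=q\ge m_{\new}$.
If $j>1$ and $g$ is incorrect, then $j<N$, and $m_{\new}\le3$ by property 2.
If $j=1$, then $m_{\old}=q$, and $g$ is incorrect because $p_0=0$, so again
$m_{\new}\le3$.
In each case the weight is at most zero.

Let $Y$ be the diagonal operator on $\HH$ with entries $f$.
The vectors defining $\Pi_a$ have disjoint supports, and each has amplitudes of
equal magnitude on its block.
The claim therefore gives $\Pi_aY\Pi_a\preceq0$.
For a vector $\psi$, let $u=\Pi_a\psi$ and $v=R_a\psi$.
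Then
\[
\bra\psi Y\ket\psi\le2q\|u\|\|v\|+q\|v\|^2
\le\frac{\|u\|^2}{4N}+(4Nq^2+q)\|v\|^2
\le\frac{\|\psi\|^2}{4N}+q^3\|v\|^2 .
\]
So $Z=q^{-3}(Y-I/(4N))$ satisfies $Z\preceq R_a$ for all $a$.
Also $\|Z\|\le1$ and $\tr Z\ge D/(4Nq^3)\ge\delta D$.
Consequently
$\sum_a\tr(R_aE_a)\ge\tr(Z\sum_aE_a)\ge\delta D-\|\sum_aE_a-I\|_1$.
\qed

In particular, the verifier of Figure~\ref{fig:log} accepts a true formula with
certainty and rejects a false one with probability at least $\delta$.

\section{Answers of constant size}\label{sec:short}

From now on let $S=16k/\delta$.
This is a power of two, polynomial in $n$.

\subsection{Three symbols}

Add a clock register with basis $\ket0,\ldots,\ket k$.
For $1\le a\le k$ write $\ket{a_\pm}=\ket{a-1}\pm\ket a$, without normalization.
Define a positive definite matrix on the clock by
\[
C=S\proj0+\sum_{a=1}^k\Bigl(S^2\proj{a_-}+\proj{a-1}+\proj a\Bigr).
\]
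Note that $\tr C\le5kS^2$.
For $t\in\{0,1,2\}$, let $P_t$ project onto the clock values that lie in no pair
$\{a-1,a\}$ with $a\equiv t\pmod3$, and let
\[
H_t=\sum_{a\equiv t}\proj{a_+}\otimes R_a+S^4\,P_t\otimes I .
\]

The verifier sends half of a maximally entangled state on two copies of
$\mathbb{C}^{k+1}\otimes\HH$.
On answer $t$ it rejects according to the operator
$C^{1/2}H_tC^{1/2}/\Gamma$, where $\Gamma=5kS^2(k+1)(S^4+2)$.
This operator is a combination, with nonnegative coefficients summing to at most
$1$, of polynomially many projections $\proj w\otimes R_a$ and
$\proj w\otimes I$.
Each $w$ is an explicit unit vector of polynomial dimension.
By choosing a term at random and measuring it, the verifier implements the test
in polynomial time with exponentially small error.

Conjugation by $C^{1/2}$ puts the prover's measurements in one-to-one
correspondence with triples $X_0,X_1,X_2\succeq0$ whose sum is $C\otimes I$.
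The rejection probability is the \emph{cost} $\sum_t\tr(H_tX_t)$ divided by
$\Gamma(k+1)D$.
Theorem~\ref{thm:main}(a) thus follows from the next lemma.

\begin{lemma}
If $Q$ is true, some triple has cost at most $2kD$.
If $Q$ is false, every triple has cost more than $8kD$.
\end{lemma}
{\bf Proof.}
Suppose $Q$ is true.
Take the $M_a$ from Lemma~\ref{lem:key}, and put $M_{>a}=\sum_{b>a}M_b$.
On the clock values $a-1$ and $a$ define
\[
X^{(a)}=\begin{pmatrix}(S^2+1)I+S\,M_{>a-1}&-S^2I\\
-S^2I&(S^2+1)I-S\,M_{>a}\end{pmatrix}.
\]
The projections $M_{>a}\preceq M_{>a-1}$ commute, so positivity can be checked
on their joint eigenspaces.
The worst case is that both equal $1$, and then the determinant is
$(S^2+1)^2-S^2-S^4>0$.
Since $M_{>0}=I$ and $M_{>k}=0$, the $X^{(a)}$ sum to $C\otimes I$.
Let $X_t=\sum_{a\equiv t}X^{(a)}$.
Then $P_tX_t=0$, and $\bra{a_+}X_t\ket{a_+}=2I+SM_a$ for $a\equiv t$.
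As $R_aM_a=0$, the cost is $2\sum_a\tr R_a\le2kD$.

Suppose $Q$ is false and some triple has cost at most $8kD$.
Put $E_a=\bra{a_+}X_{a\bmod3}\ket{a_+}/S$.
These operators are positive semidefinite, and
$\sum_a\tr(R_aE_a)\le8kD/S=\delta D/2$.
We show that they nearly sum to the identity.
Consider the sum of the blocks on the three central diagonals,
\[
\Phi(X)=\sum_{|b-b'|\le1}\bra bX\ket{b'} .
\]
We have $\|\Phi(X)\|_1\le4k\|X\|_1$ and $\Phi(C\otimes I)=(S+2k)I$.
Let $\overline X_t=(I-P_t)X_t(I-P_t)$.
Two pairs $\{a-1,a\}$ with the same residue modulo $3$ are neither overlapping
nor adjacent, so $\Phi(\overline X_t)=S\sum_{a\equiv t}E_a$.
Therefore
\[
\sum_aE_a-I=\frac{2k}{S}\,I-\frac1S\sum_t\Phi(X_t-\overline X_t).
\]
Now $\tr(P_tX_t)\le8kD/S^4$ and $\tr X_t\le5kS^2D$, so (\ref{eq:cs}) gives
$\|X_t-\overline X_t\|_1\le13kD/S$.
Hence
\[
\Bigl\|\sum_aE_a-I\Bigr\|_1\le\frac{2kD}{S}+\frac{156k^2D}{S^2}
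\le\frac{\delta D}8+\delta^2D\le\frac{\delta D}{4},
\]
which contradicts Lemma~\ref{lem:key}.
\qed

\begin{corollary}
Given circuits for three equally likely mixed states, it is PSPACE-complete to
decide whether the optimal probability of identifying the state is at least $c$
or at most $s$, where $c-s$ is inverse-polynomial.
\end{corollary}
{\bf Proof.}
The problem is in QIP, since a verifier can send one of the states and ask for
its label.
For hardness we use the padding of Hu and Liu \cite{HL}.
To prepare $\rho_t$, choose $t'\in\{0,1,2\}$ uniformly.
If $t'=t$, output the label $t$.
Otherwise run the verifier above with answer $t$.
Output the prover's halves of the EPR pairs if it accepts, and the label $t'$ if
it rejects.
Labels are stored in a separate direct summand, so the two summands can be
optimized separately.
Each label $t'$ has probability exactly $1/3$ under $\rho_{t'}$ and at most
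$1/3$ under the other two states.
The optimal success probability is thus $1/3+2p/9$, where $p$ is the maximum
acceptance probability of the verifier.
\qed

\subsection{An operator between upper and lower bounds}

We next work on $\mathbb{C}^k\otimes\HH$.
Let $\Pi=\sum_a\proj a\otimes\Pi_a$ and $R=I-\Pi$.
Let $h_1,\ldots,h_k$ be the Walsh--Hadamard basis of $\mathbb{C}^k$, let
$J_b=\proj{h_b}\otimes I$, and let $K=2S^2k^2$.
Define $L_0=0$ and $U_0=Sk\,\Pi$, and for $1\le b\le k$ define
\[
L_b=(S-1)J_b-K(I-J_b),\qquad U_b=(S+1)J_b+K(I-J_b).
\]

\begin{lemma}\label{lem:between}
If $Q$ is true, there is an operator $A$ with $L_b\preceq A\preceq U_b$ for all
$0\le b\le k$.
If $Q$ is false, every $A\succeq0$ satisfies
\[
\tr(RA)+\sum_{b=1}^k\bigl(\nu(A-L_b)+\nu(U_b-A)\bigr)\ \ge\ D .
\]
\end{lemma}
{\bf Proof.}
If $Q$ is true, take $A=Sk\sum_a\proj a\otimes M_a$.
The bounds for $b=0$ are clear.
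For $b\ge1$ we have $J_b(A-SJ_b)J_b=0$ and $\|A-SJ_b\|\le Sk$.
So for any vector $\psi$, with $u=J_b\psi$ and $v=\psi-u$,
\[
|\bra\psi(A-SJ_b)\ket\psi|\le2Sk\|u\|\|v\|+Sk\|v\|^2\le\|u\|^2+K\|v\|^2 .
\]
This says that $L_b\preceq A\preceq U_b$.

If $Q$ is false, let $\epsilon$ denote the left side of the inequality.
Put $\Delta_b=\bra{h_b}A\ket{h_b}-SI$.
For any projection $P$ on $\HH$, pairing $U_b-A$ and $A-L_b$ with
$\proj{h_b}\otimes P$ shows that
\[
-\tr P-\nu(A-L_b)\le\tr(P\Delta_b)\le\tr P+\nu(U_b-A).
\]
Applying this to the positive and negative spectral projections of $\Delta_b$,
we get $\|\Delta_b\|_1\le D+\nu(A-L_b)+\nu(U_b-A)$.
The operators $E_a=\bra aA\ket a/(Sk)$ satisfy
$\sum_aE_a-I=\sum_b\Delta_b/(Sk)$ and $\sum_a\tr(R_aE_a)=\tr(RA)/(Sk)$.
Lemma~\ref{lem:key} now gives $\delta D\le(\epsilon+kD)/(Sk)$, and so
$\epsilon\ge D$.
\qed

\subsection{One qubit}

We now prove Theorem~\ref{thm:main}(b).
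Given an operator $A$, list the differences that Lemma~\ref{lem:between}
requires to be positive:
\begin{equation}\label{eq:chain}
A_0=A,\qquad A_{2b-1}=U_b-A,\qquad A_{2b}=A-L_b\qquad(1\le b\le k).
\end{equation}
For $1\le t\le2k$ the sum $C_t=A_{t-1}+A_t$ does not depend on $A$.
It equals $U_b-L_{b-1}$ or $U_b-L_b$, and so has the form $\sum_bc_{t,b}J_b$ for
integers $1\le c_{t,b}\le2K$.
The prover's qubit will split each $C_t$ into two positive parts, and the
verifier will check by interference that adjacent splittings agree.

\paragraph{The protocol.}
The verifier retains a register with basis $\ket{t,b,w}$, where $1\le t\le2k$,
$1\le b\le k$, and $1\le w\le2K$, together with a copy of $\HH$.
Define maps into $\mathbb{C}^k\otimes\HH$ by
\[
B_t=\sum_{b}\sum_{w\le c_{t,b}}\ket{h_b}\bra{t,b,w}\otimes I,\qquad
F_t=\bra0\otimes B_t,\qquad G_t=\bra1\otimes B_t,
\]
where $\bra0$ and $\bra1$ act on the answer.
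Then $B_tB_t^*=C_t$, and $B_tB_{t'}^*=0$ for $t\ne t'$.
The verifier picks $T$ uniformly from the $2k$ operators
\[
RF_1,\qquad G_t-F_{t+1}\quad(1\le t<2k),
\]
and rejects a state $\psi$ with probability $\|T\psi\|^2/4^r$, where
$2^r=8k^2K$.

This can be done exactly.
Up to a Walsh--Hadamard transform on the output, $F_1$ and each $G_t-F_{t+1}$
have the form $W\otimes I$, for an explicit matrix $W$ with entries in
$\{0,\pm1\}$.
Pad $W$ with zero rows to size $2^r\times2^r$.
Given the input $\ket j$, prepare a uniform superposition of row indices
$\ket i$, raise a flag if $W_{ij}=0$, and otherwise apply the sign $W_{ij}$.
Then apply the Walsh--Hadamard transform to the input register.
The branch with no flag and input register zero carries $(W\otimes I)\psi/2^r$.
For $T=G_t-F_{t+1}$, reject on this branch.
For $T=RF_1$, on this branch apply the output transform, measure $a$, and run
steps 2 and 3 of Figure~\ref{fig:log}.
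Accept on all other branches.

A strategy $X$ is therefore rejected with probability $\epsilon/(D\,\poly(n))$,
where $\epsilon=\sum_T\tr(TXT^*)$.

\paragraph{Completeness.}
Let $Q$ be true, and take $A$ from Lemma~\ref{lem:between}, so that every $A_t$
is positive semidefinite.
Write $B_t^+=B_t^*C_t^{-1}$ for $1\le t\le2k$, and $B_0^+=B_{2k+1}^+=0$.
Put $V_t=\ket1\otimes B_t^++\ket0\otimes B_{t+1}^+$ and
\[
X=\sum_{t=0}^{2k}V_tA_tV_t^*+\proj0\otimes\Bigl(I-\sum_{t=1}^{2k}B_t^+B_t\Bigr).
\]
The operators $B_t^+B_t$ are mutually orthogonal projections, so $X\succeq0$.
Tracing the qubit out of the first sum leaves
$\sum_tB_t^+(A_{t-1}+A_t)(B_t^+)^*=\sum_tB_t^+B_t$.
Hence $X$ is a valid strategy.
Every $F_t$ and $G_t$ annihilates the last term of $X$.
Moreover $G_tV_{t'}$ and $F_{t+1}V_{t'}$ both equal $I$ if $t=t'$, and both
vanish otherwise.
Thus $(G_t-F_{t+1})X=0$ and $RF_1XF_1^*R=RAR=0$, and the verifier never rejects.

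\paragraph{Soundness.}
Let $Q$ be false and let $X$ be any strategy.
The operators $X_t^-=F_tXF_t^*$ and $X_t^+=G_tXG_t^*$ are positive semidefinite
and sum to $C_t$, whose trace is at most $2KkD$.
By (\ref{eq:cs}),
\[
\|X_t^+-X_{t+1}^-\|_1\le\kappa,\qquad\text{where }\kappa=2\sqrt{2KkD\epsilon}.
\]
Set $A=X_1^-$, and define the $A_t$ by (\ref{eq:chain}).
Then $X_1^+=A_1$ and $X_{t+1}^+-A_{t+1}=A_t-X_{t+1}^-$, so by induction
$\|X_t^+-A_t\|_1\le(t-1)\kappa$.
It follows that $\nu(A_t)\le2k\kappa$ for every $t$.
Also $\tr(RA)\le\epsilon$.
Lemma~\ref{lem:between} gives $D\le\epsilon+4k^2\kappa$, whence
$\epsilon\ge D/\poly(n)$.
This completes the proof of Theorem~\ref{thm:main}.

\section{Separability of states given by circuits}\label{sec:sep}

To prove Theorem~\ref{thm:sep}, we build a state whose separable decompositions
correspond to the operators $A$ of Lemma~\ref{lem:between}.

\subsection{The state}

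Let $r$ now be the least integer with $2^{2r-1}\ge k+1$, and let $m=4r+1$.
Let $\mathcal{B}$ be the family of subsets of $\{1,\ldots,m\}$ of size at most
$r$, and let $\beta=|\mathcal{B}|$.
Both $2^m$ and $\beta$ are polynomial in $n$.
For $y\in\{0,1\}^m$ write $\chi_T(y)=\prod_{i\in T}(-1)^{y_i}$, and put
\[
\ket{v_y}=\sum_{T\in\mathcal{B}}\chi_T(y)\ket T,\qquad
P_y=\proj{v_y}\otimes\proj{v_y}.
\]
As functions of $y$, the entries of $P_y$ are exactly the characters $\chi_T$
with $|T|\le m-1$.
In particular,
\begin{equation}\label{eq:parity}
\sum_y(-1)^{|y|}P_y=0 .
\end{equation}
Split $y=(z,w)$, where $z$ has $2r+1$ bits and $w$ has $2r$ bits.
The entries of $v_y\otimes v_y$ are characters involving at most $2r$ bits, so
$\sum_z(-1)^{|z|}v_{(z,w)}\otimes v_{(z,w)}=0$ for each $w$.
By Cauchy--Schwarz,
\begin{equation}\label{eq:dom}
P_{(0,w)}\preceq2^{2r+1}\sum_{z\ne0}P_{(z,w)} .
\end{equation}

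We attach an operator $O_y$ on $\mathbb{C}^k\otimes\HH$ to each $y$.
Among the points $(0,w)$, choose $k+1$ of even parity to carry
$-L_0,\ldots,-L_k$, and $k+1$ of odd parity to carry $U_0,\ldots,U_k$.
Every other point carries $2^{2r+1}K\,I$.
Define
\[
\rho=\frac1\tau\sum_yP_y\otimes O_y,
\]
where $\tau\le D\,\poly(n)$ makes the trace $1$.
The first factor $\mathbb{C}^{\mathcal{B}}$ belongs to Alice, and everything
else belongs to Bob.
Since $O_y\succeq-KI$ for all $y$, inequality (\ref{eq:dom}) shows that
$\rho\succeq0$.

A circuit can prepare $\rho$ with exponentially small error.
Indeed, if we omit the term containing $U_0$, what remains is $\Theta\otimes I$
for an explicit matrix $\Theta$ of polynomial size, and $\Theta\succeq0$ by the
same argument.
The omitted term is proportional to $P_y\otimes\Pi$.
Here $\Pi$ is proportional to the uniform mixture of the states
$\ket{j,g,s}\ket{e(j,\ell,g),s}$, and the allowed triples $(j,\ell,g)$ are easy
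to count and to sample.

\subsection{Proof of correctness}

Suppose $Q$ is true, and take $A$ from Lemma~\ref{lem:between}.
By (\ref{eq:parity}),
\[
\tau\rho=\sum_yP_y\otimes\bigl(O_y+(-1)^{|y|}A\bigr).
\]
Every operator in parentheses is positive semidefinite, so $\rho$ is separable.

For false $Q$ we use the fact that the span $\mathcal{W}$ of the vectors
$v_y\otimes v_y$ contains, up to scalars, no other product vectors.
The next lemma is a robust form of this fact.
Write $\mathcal{K}=\mathbb{C}^k\otimes\HH$.

\begin{lemma}\label{lem:round}
Let $\alpha\in\mathbb{C}^{\mathcal{B}}$ and
$\xi\in\mathbb{C}^{\mathcal{B}}\otimes\mathcal{K}$ be unit vectors, and let
$\theta$ be the distance from $\alpha\otimes\xi$ to
$\mathcal{W}\otimes\mathcal{K}$.
There are $y\in\{0,1\}^m$ and $\zeta\in\mathcal{K}$ with
$\|\alpha\otimes\xi-v_y\otimes v_y\otimes\zeta\|\le\min\{1,\beta^{O(1)}\theta\}$.
\end{lemma}
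{\bf Proof.}
We may assume $\theta\le\beta^{-c}$ for a large constant $c$, since otherwise
$\zeta=0$ works.
Let $\approx$ denote equality up to $\beta^{O(1)}\theta$, and write
$\xi=\sum_T\ket T\otimes\xi_T$.
The $(T,T')$ entry of a vector in $\mathcal{W}$ depends only on the symmetric
difference $T\triangle T'$.
Hence
\[
\alpha_T\,\xi_{T'}\approx\alpha_U\,\xi_{U'}\qquad\text{whenever }
T\triangle T'=U\triangle U'.
\]
Choose $T_0$ with $|\alpha_{T_0}|\ge\beta^{-1/2}$, and let
$\zeta_0=\xi_{T_0}/\alpha_{T_0}$.
From $\alpha_{T_0}\xi_T\approx\alpha_T\xi_{T_0}$ we get
$\xi\approx\alpha\otimes\zeta_0$, and so $\|\zeta_0\|\approx1$.
Thus $\alpha_T\alpha_{T'}\approx\alpha_U\alpha_{U'}$ whenever
$T\triangle T'=U\triangle U'$.
In particular $\alpha_T^2\approx\alpha_\emptyset^2$ for all $T$, which gives
$\beta|\alpha_\emptyset|^2\approx1$.

Put $u_T=\alpha_T/\alpha_\emptyset$.
Then $u_T^2\approx1$, so there is a $y$ with $u_{\{i\}}\approx(-1)^{y_i}$ for
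all $i$.
For $|T|<r$ and $i\notin T$ we have
$u_{T\cup\{i\}}\approx u_Tu_{\{i\}}\approx(-1)^{y_i}u_T$.
Adding at most $r$ such errors shows that $u_T\approx\chi_T(y)$.
Hence $\alpha\approx\alpha_\emptyset v_y$, and we take
$\zeta=\alpha_\emptyset^2\zeta_0$.
\qed

Now let $Q$ be false, and let $\sigma$ be a separable state with
$\|\sigma-\rho\|_1=\eta$.
Write $\sigma$ as a mixture of pure product states.
Since $\rho$ is supported on $\mathcal{W}\otimes\mathcal{K}$, the mean of
$\theta^2$ over this mixture is at most $\eta$.
Applying Lemma~\ref{lem:round} to each term, we obtain operators $E_y\succeq0$
with
\[
\Bigl\|\sum_yP_y\otimes(E_y-O_y)\Bigr\|_1\le\kappa,\qquad\text{where }
\kappa=\tau\beta^{O(1)}\sqrt\eta .
\]
The blocks of this operator include $\sum_y\chi_T(y)(E_y-O_y)$ for every $T$
with $|T|<m$, and each block has trace norm at most $\kappa$.
By Fourier inversion there is an operator $A'$ such that
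\[
\|E_y-O_y-(-1)^{|y|}A'\|_1\le\kappa\qquad\text{for all }y .
\]
Let $A$ be the operator $E_y$ at the point carrying $-L_0=0$.
Then $A\succeq0$ and $\|A-A'\|_1\le\kappa$.
So each of $A-L_b$ and $U_b-A$ is within $2\kappa$ of a positive semidefinite
operator.
Since $RU_0=0$, this also gives $\tr(RA)\le\nu(U_0-A)\le2\kappa$.
Lemma~\ref{lem:between} now implies $(4k+2)\kappa\ge D$.
Therefore $\rho$ is at trace-norm distance at least some $\eta_0=1/\poly(n)$
from every separable state.
Embedding the two systems in registers of qubits does not change this distance,
as local channels undo the embedding.

It remains to amplify the distance and make it visible to local measurements.
The conditioning argument that follows is standard \cite{Piani,BHLP}.
By the minimax theorem there is a Hermitian $H$ with $\|H\|\le1$ and
$\tr H(\rho-\sigma)\ge\eta_0$ for all separable $\sigma$.
Let $d=\poly(n)$ be the dimension of Alice's register, and expand
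$H=\sum_PP\otimes H_P$ over her $d^2$ Pauli operators.
Each $H_P$ is Hermitian with norm at most $1$.
Let Bob choose $P$ at random and measure $(I\pm H_P)/2$, and let Alice then
measure $P$.
The product of their signs has mean $\mu=\tr(H\rho)/d^2$ on $\rho$.
On any separable state its mean is at most $\mu-\gamma$, where
$\gamma=\eta_0/d^2$.

Perform this test on each of $M$ copies, and compare the average with
$\mu-\gamma/2$.
This is a one-way LOCC measurement.
If the joint state of the $M$ copies is separable between Alice and Bob, it
remains so after conditioning on earlier outcomes, so each product of signs has
conditional mean at most $\mu-\gamma$.
By the Azuma--Hoeffding inequality, the test errs with probability at most
$e^{-M\gamma^2/8}$, both on $\rho^{\otimes M}$ and on every separable state.
For a suitable polynomial $M$, the state $\rho^{\otimes M}$ is thus at one-way
LOCC distance at least $2-\epsilon/2$ from every separable state when $Q$ is
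false.
It is separable when $Q$ is true.
The reduction outputs a circuit preparing $\rho^{\otimes M}$ to within
$\epsilon/2$, and Theorem~\ref{thm:sep} follows.

\section{Conclusions and Open Problems}\label{sec:end}

With shared EPR pairs and an inverse-polynomial gap, a two-valued answer gives
BQP \cite{HL}, and we have shown that a three-valued answer gives PSPACE.
Our three-valued protocol has two-sided error, while four values suffice for
perfect completeness.
What can be proved with three values and perfect completeness?
For a constant gap, answers of $O(\sqrt{\log n})$ bits give BQP and answers of
polynomial length give PSPACE; what lies between?

Before amplification, Alice holds only $O(\log n)$ qubits of the state in
Section~\ref{sec:sep}.
Does separability testing at inverse-polynomial distance remain PSPACE-hard when
she holds a single qubit?

\end{document}
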